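\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}

\newcommand\PP{\mathbb P}
\newcommand\LL{\mathbb L}
\newcommand\EE{\mathbb E}
\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\cO{\mathcal O}
\newcommand\cF{\mathcal F}
\newcommand\cI{\mathcal I}
\newcommand\cX{\mathcal X}
\newcommand\cB{\mathcal B}
\newcommand\fc{\mathfrak c}
\newcommand\fC{\mathfrak C}
\newcommand\fE{\mathfrak E}
\newcommand\fQ{\mathfrak Q}
\newcommand\udot{^{\bullet}}
\newcommand\vir{\mathrm{vir}}
\newcommand\vd{\mathrm{vd}}
\DeclareMathOperator{\Ob}{Ob}
\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Eu}{Eu}

\numberwithin{equation}{section}
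\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem*{thm*}{Theorem}
\newtheorem*{defthm*}{Definition/Theorem}

\title{Rigidity of the intrinsic normal cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Summary}
Let $\phi\colon E\udot\to\LL_M$ be a perfect obstruction theory on a complex quasi-projective scheme $M$. Siebert \cite{Sie} and Thomas \cite{Th} express the resulting virtual classes through the Fulton class $c_F(M)$ and its K-theoretic version $\Lambda_M$,
\begin{equation}\label{ST}
[M]^{\vir}=\big[s\big((E\udot)^\vee\big)\cap c_F(M)\big]_{\vd}\,,\qquad
\cO_M^{\vir}=\left[\frac{\Lambda_M}{\Lambda\udot(E\udot)}\right]_{t=1}.
\end{equation}
Neither formula mentions $\phi$. We show that $\phi$ disappears much earlier, before any intersection theory is done. It places the intrinsic normal cone in the obstruction sheaf $\Ob=h^1((E\udot)^\vee)$ as a cycle $\fc$, and this cycle cannot move.

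\begin{defthm*}
Given two perfect obstruction theories on $M$, \emph{every} isomorphism of coherent sheaves $\Ob\cong\Ob'$ takes $\fc$ to $\fc'$. Hence any coherent sheaf which is locally isomorphic to the obstruction sheaf of a local perfect obstruction theory contains a canonical cone, and defines a virtual cycle on $M$.
\end{defthm*}

\noindent The gluing constructions of Chang--Li \cite{CL} and Kiem--Savvas \cite{KS} ask that the transition maps respect obstructions. For the virtual cycle, then, no such condition is needed. Theorem \ref{rigid} also treats arbitrary homomorphisms, and contains Kiem--Li's cone reduction by a cosection \cite{KL}.
\medskip

Our main applications are to fourfolds. Moduli of sheaves on a Calabi--Yau fourfold carry a 3-term obstruction theory $\EE\to\LL_M$ with a quadratic form. From this Oh and Thomas build a virtual cycle and a twisted virtual structure sheaf $\widehat\cO^{\vir}_M$, and they raise the question of analogues of \eqref{ST} \cite[Section 5]{OT}. The K-theory class of $\EE$ does not determine these classes. For instance, on $M=\PP^1$ the obstruction bundles $\cO(k)\oplus\cO(-k)$ all have the same K-theory class, but give virtual cycles of degree $\pm k$. We prove that the complex itself does determine them.

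\begin{thm*}
On a connected projective scheme $M$, the Oh--Thomas classes $[M]^{\vir}$ and $\widehat\cO^{\vir}_M$ depend, up to sign, only on the isomorphism class of the complex $\EE$. They depend neither on the map to $\LL_M$ nor on the quadratic form.
\end{thm*}

\noindent We deduce closed formulae when $\EE$ splits (Corollary \ref{split}). For an isolated point there is a formula involving only the scheme (Proposition \ref{point}).

Since the map to $\LL_M$ is irrelevant, it need not exist globally. This lets us drop the Calabi--Yau condition when counting points. Let $X$ be a smooth projective fourfold with a square root $K^{1/2}$ of its canonical bundle. The complex $R\mathrm{Hom}(I,I\otimes K^{1/2})_0[3]$ on $\Hilb^nX$ is self-dual, but it comes with a map to the cotangent complex only locally.

\begin{thm*}
This complex defines a canonical class $[\Hilb^nX]^{\vir}\in A_n(\Hilb^nX)_\Q$, equal to the Oh--Thomas cycle when $X$ is Calabi--Yau and $K^{1/2}=\cO_X$. For any line bundle $L$ on $X$,
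\begin{equation}\label{mac}
\sum_{n\ge0}q^n\int_{[\Hilb^nX]^{\vir}}e\big(L^{[n]}\big)\ =\ \mathsf M(-q)^{\int_Xc_1(L)\left(c_3-\frac12c_1c_2+\frac18c_1^3\right)},
\end{equation}
where $c_i=c_i(X)$ and $\mathsf M(q)=\prod_{n\ge1}(1-q^n)^{-n}$.
\end{thm*}

\noindent For example, $\cO(1)$ on a quartic fourfold gives $\mathsf M(-q)^{-56}$. The Calabi--Yau case of \eqref{mac} was conjectured by Cao--Kool \cite{CK}. Park \cite{Pa} proved it for very ample $L$, and we use his result to fix some universal constants.

Finally, Section \ref{Beh} removes the symmetry hypothesis from Behrend's theorem \cite{Be}. If $M$ is projective and $\Ob$ is abstractly isomorphic to $\Omega_M$, then $\deg[M]^{\vir}=\chi(M,\nu_M)$.
\medskip

Here is why the cone is rigid. Its points are the obstructions to extending jets $\gamma\colon\Spec\C[t]/t^m\to M$. Rescaling $t$ moves a jet in the direction $t\dot\gamma$ and rescales its obstruction, which is the reason the cone is a cone. An endomorphism $g$ of $\Ob$ lifts to an endomorphism $g_0$ of tangent vectors. Moving the jet in the direction $g_0(t\dot\gamma)$ instead moves its obstruction $v$ in the direction $g(v)$.

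\section{Rigidity}\label{Rig}
Schemes are quasi-projective over $\C$, points are closed, and ``locally'' means \'etale locally. We write $|C|$ for the support of a scheme or cycle $C$.

By a \emph{cycle in a coherent sheaf} $\cF$ we mean a cycle in $V$ for every locally defined surjection $V\to\cF$ from a vector bundle. These must be compatible with restriction, and with pullback by surjections $V'\to V$ over $\cF$. The support is a set of pairs $(x,v)$ with $v\in\cF|_x$.

A perfect obstruction theory with dual $E_0\to E_1$ embeds the intrinsic normal cone $\fC_M$ in $[E_1/E_0]$, giving an $E_0$-invariant cone in $E_1$ \cite{BF}. Its fundamental cycle defines a cycle $\fc$ in $\Ob=\coker(E_0\to E_1)$. The virtual cycle is $0_V^![\fc_V]$ for any global surjection $V\to\Ob$; see \cite{LT, Be, CL}.

\begin{thm}\label{rigid}
Let $(\Ob,\fc)$ and $(\Ob',\fc')$ come from two perfect obstruction theories on $M$. Every homomorphism $\Ob\to\Ob'$ maps $|\fc|$ into $|\fc'|$. Every isomorphism maps $\fc$ to $\fc'$.
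\end{thm}

\begin{proof}
The claim is local, so we shrink $M$ about a point $x_0$. Embed it in a smooth affine $A$ with $T_A$ trivial and $\dim A=\dim T_{x_0}M$, and let $I$ be its ideal. A perfect obstruction theory is then represented by a surjection $\cO_M^r\to I/I^2$, which we lift to generators $s=(s_1,\dots,s_r)$ of $I$. So
\begin{equation}\label{chart}
\Ob=\coker\big(ds\colon T_A|_M\to\cO_M^r\big),\qquad ds|_{x_0}=0,
\end{equation}
and $\fc$ is given by the normal cone $C=C_MA\subset M\times\C^r$.

Appending a zero to $s$ replaces $(\Ob,\fc)$ by $(\Ob\oplus\,\cO_M,\fc\times0)$. So we may assume that both theories have the same $r$. This is automatic when $\Ob\cong\Ob'$, because $r=\dim\Ob|_{x_0}$. Two generating $r$-tuples of an ideal in a local ring differ by an invertible matrix, so we may also assume that both theories have the same $s$. Our homomorphism now lifts to matrices $g$ and $g_0$ over $\cO_A$ with
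\begin{equation}\label{lift}
ds\circ g_0\ \equiv\ g\circ ds\pmod I.
\end{equation}
If it is an isomorphism then $g$ is invertible near $x_0$, by \eqref{chart}.

\smallskip\noindent\emph{Step 1: jets.} For $m\ge1$ let $J_m$ be the smooth affine scheme of jets $\gamma\colon\Spec\C[t]/t^{m+1}\to A$. Write
$$
s(\gamma)=\sigma_0+\sigma_1t+\dots+\sigma_mt^m,\qquad\sigma_i\colon J_m\to\C^r.
$$
Let $Y_m\subset J_m$ be the subscheme $\sigma_0=\dots=\sigma_{m-1}=0$, and define
$$
\ob_m\colon Y_m\to M\times\C^r,\qquad\gamma\mapsto(\gamma(0),\sigma_m).
$$
We need the description of the cone by curvilinear obstructions from \cite[Section 4]{BF},
\begin{equation}\label{arcs}
|C|\ =\ \bigcup\nolimits_{m\ge1}\ob_m(Y_m).
\end{equation}
To see it, recall that $C$ is the fibre over $\tau=0$ of the closure of the graph $\{(x,s(x)/\tau,\tau):\tau\ne0\}$. Any point of $C$ is the limit of a formal arc in this graph, and after reparameterising the arc we have $\tau=t^m$. Conversely, any $\gamma\in Y_m$ extends to a formal arc in $A$, which we lift to the graph by setting $\tau=t^m$.

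\smallskip\noindent\emph{Step 2: a vector field.} A tangent vector to $J_m$ at $\gamma$ is a section of $\gamma^*T_A$. Since $t\dot\gamma$ is well defined modulo $t^{m+1}$, we get a vector field
$$
\xi(\gamma):=g_0(\gamma)\,t\dot\gamma
$$
on $J_m$. It annihilates functions of $\gamma(0)$. By \eqref{lift},
$$
\sum_i\xi(\sigma_i)t^i\ =\ ds\big(g_0(\gamma)\,t\dot\gamma\big)\ =\ g(\gamma)\sum_ii\sigma_it^i\ +\ t\,h\sum_i\sigma_it^i
$$
for some matrix $h$ over $\cO_{J_m}[t]/t^{m+1}$. Comparing coefficients gives
$$
\xi(\sigma_i)\ \equiv\ i\,g(\gamma(0))\,\sigma_i\pmod{\sigma_0,\dots,\sigma_{i-1}}.
$$
So $\xi$ descends to a derivation of $\cO_{Y_m}$. Moreover $\xi\circ\ob_m^*=m\ob_m^*\circ D$, where $D$ is the fibrewise linear vector field $v\mapsto gv$ on $M\times\C^r$.

It follows that $D$ preserves the ideal $\ker\ob_m^*$. In characteristic zero it then preserves the radical of this ideal \cite{Se}. Intersecting over $m$ and using \eqref{arcs}, we find that $D$ preserves the ideal of $|C|$.

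\smallskip\noindent\emph{Step 3: integration.} By Step 2, $\exp(g|_x)$ preserves the fibre $|C|_x$ for each $x\in M$. Any polynomial in $g$ also satisfies a relation \eqref{lift}, and an invertible complex matrix is the exponential of a polynomial in itself. So $g|_x+\epsilon$ preserves $|C|_x$ for all small $\epsilon\ne0$, and therefore for $\epsilon=0$. This proves the first claim.

Now let $C_i$ be an irreducible component of $|C|$. By what we have just proved, the map
$$
C_i\times\C\longrightarrow M\times\C^r,\qquad(x,v,\lambda)\mapsto\big(x,(1-\lambda)v+\lambda gv\big)
$$
lands in $|C|$. Its image is irreducible and contains $C_i$, so it equals $C_i$. Thus $gC_i\subset C_i$. An invertible $g$ therefore preserves each component, and so the cycle $[C]$.
\end{proof}

Applying this to maps $(0,\sigma)\colon\Ob\to\Ob\oplus\,\cO_M$ recovers the result of \cite{KL} that
\begin{equation}\label{cosec}
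\text{every local cosection $\sigma\colon\Ob\to\cO_M$ vanishes on $|\fc|$.}
\end{equation}

\begin{cor}
Suppose that $\cF$ is locally isomorphic to the obstruction sheaf of a local perfect obstruction theory. Then the local cycles $\fc$ glue to a cycle in $\cF$ which is independent of all choices. It defines a virtual cycle $0_V^![\fc_V]\in A_*(M)$, independent of the surjection $V\to\cF$.
\end{cor}

\begin{proof}
The local cycles agree on overlaps by Theorem \ref{rigid}, and cycles satisfy \'etale descent. Any two surjections $V\to\cF$ are dominated by a third.
\end{proof}

\noindent\textbf{Remark.} The cone is rigid as a cycle, but not as a scheme. On $\Spec\C[x]/x^2$ the generators $(x^2,0)$ and $(x^2,x^3)$ have the same derivative, yet their cones are $\{v_2=0\}$ and $\{v_2=xv_1\}$. So we do not obtain a virtual structure sheaf from a general $\cF$. Nor do we claim deformation invariance in this generality. In characteristic $p$ the Theorem is false: take $s=(x^p,0)$ and swap the two summands of $\Ob=\cO_M^2$.

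\section{Siebert's theorem for fourfolds}\label{Four}
We recall the construction of \cite{OT}, in the form given in \cite[Section 1]{Pa}. Let $\EE$ be a perfect complex of amplitude $[-2,0]$ and even rank. A \emph{form} on $\EE$ is an isomorphism $\theta\colon\EE^\vee[2]\to\EE$ with $\theta^\vee[2]=\theta$. The pair $(\EE,\theta)$ has a self-dual resolution
\begin{equation}\label{res}
T\xrightarrow{\ a\ }E\xrightarrow{\ a^*\ }T^*
\end{equation}
with $E$ an orthogonal bundle. An orientation of $\EE$ amounts to an orientation of $E$. The form defines a quadratic function on the cone stack
$$
\fE:=h^1/h^0(\EE^\vee)\ \subset\ [E/T],
$$
whose zero locus we call $\fQ$. Given an orientation there is a square root Gysin map $\sqrt{0^!}$ from cycles on $\fQ$ to $A_*(M)_\Q$. It pulls a cycle back to $E$ and applies the square root Euler class $\sqrt e(E)$, localised by the tautological section. It is bivariant, and multiplicative for orthogonal sums \cite{OT, KP, Pa}.

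An \emph{Oh--Thomas theory} is an oriented $(\EE,\theta)$ together with an obstruction theory $\phi\colon\EE\to\LL_M$ which embeds $\fC_M$ in $\fQ$. Writing $C\subset E$ for the pullback of $\fC_M$, its virtual classes are
$$
[M]^{\vir}=\sqrt{0_E^!}\,[C],\qquad\widehat\cO_M^{\vir}=\sqrt{0_E^*}\,[\cO_C]\cdot\sqrt{\det T^*}.
$$
They are defined with $\Z[\frac12]$ coefficients, and do not depend on \eqref{res}. Both change sign with the orientation. Both Gysin maps commute with pushforward from $|C|$ to $C$.

\begin{prop}\label{local}
Suppose that $\EE$ is locally isomorphic, just as a complex, to the complex underlying a local Oh--Thomas theory. Then there is a unique cycle $\fc$ on $\fE$ which equals the image of $[\fC_M]$ for every local obstruction theory $\EE\to\LL_M$. It is supported in $\fQ$ for \emph{every} form on $\EE$.
\end{prop}

So any form and orientation on such an $\EE$ define a virtual cycle $\sqrt{0^!}\,[\fc]$.

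\begin{proof}
Locally write $\EE=\{E^{-2}\to E^{-1}\to E^0\}$. An obstruction theory $\phi$ restricts to a perfect obstruction theory on $\{E^{-1}\to E^0\}$, whose obstruction sheaf does not involve $\phi$. Apply Theorem \ref{rigid} to the identity map of this sheaf. It shows that the image of $[\fC_M]$ is independent of $\phi$. So these cycles glue, and the result is invariant under local automorphisms of $\EE$.

Let $\theta$ be a form, and fix $(x,v)\in|\fc|$, where $v\in h^1(\EE^\vee|_x)$. Near $x$ there is a form $\theta_0$ whose quadratic function vanishes on $|\fc|$. Write $\theta=g\theta_0$. Then also $\theta=\theta_0g^\vee$ by symmetry, so
$$
(1+\lambda g)\,\theta_0\,(1+\lambda g)^\vee\ =\ \theta_0+2\lambda\,\theta+\lambda^2g\theta_0g^\vee.
$$
For all but finitely many $\lambda\in\C$ the map $1+\lambda g$ is an automorphism near $x$, so it preserves $|\fc|$. For these $\lambda$ the quadratic function of the left hand side vanishes at $v$. The coefficient of $\lambda$ shows that the quadratic function of $\theta$ does too.
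\end{proof}

The next lemma is a classical piece of linear algebra.

\begin{lem}\label{root}
If $\End(\EE)$ is finite dimensional, then any two forms on $\EE$ are isometric. The same holds for invariant forms on an equivariant complex whose invariant endomorphisms are finite dimensional.
\end{lem}

\begin{proof}
Write $\theta_1=g\theta_0=\theta_0g^\vee$. As $g$ is invertible and algebraic over $\C$, it has a square root $h$ which is a polynomial in $g$. Then $h\theta_0h^\vee=h^2\theta_0=\theta_1$.
\end{proof}

\begin{thm}\label{sieb}
Let $M$ be connected and projective. Two Oh--Thomas theories on $M$ with isomorphic underlying complexes have the same $[M]^{\vir}$ and the same $\widehat\cO_M^{\vir}$, up to a common sign.
\end{thm}

\begin{proof}
By Lemma \ref{root} we may assume that they have the same $(\EE,\theta)$. After a change of sign they also have the same orientation. Fix one resolution \eqref{res}. The two maps $\phi_0,\phi_1$ give cones $C_0,C_1\subset E$, which have the same cycle by Proposition \ref{local}. So the virtual cycles agree.

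For K-theory, set $\phi_\lambda=(1-\lambda)\phi_0+\lambda\phi_1$. It fails to be an obstruction theory on the support of $h^0\oplus h^{-1}$ of its mapping cone, a closed subset of $M\times\C$. As $M$ is proper, $\phi_\lambda$ is therefore a relative obstruction theory for $M\times U\to U$, for some open $U\subset\C$ containing $0$ and $1$.

We obtain a cone $\mathcal C\subset E\times U$ with fibres $C_\lambda$. It is smooth over $\fC_M\times U$, and so flat over $U$. By Proposition \ref{local} its support is $|C_0|\times U$. Every class in $K_0(|C_0|\times U)$ is pulled back from $|C_0|$, so the restrictions $[\cO_{C_0}]$ and $[\cO_{C_1}]$ of $[\cO_{\mathcal C}]$ are equal in $K_0(|C_0|)$. Now apply $\sqrt{0_E^*}$.
\end{proof}

When $\EE$ splits we get \eqref{ST} itself. The splitting need not be compatible with $\theta$ or with $\phi$.

\begin{cor}\label{split}
Let $M$ be connected and projective, with an Oh--Thomas theory. Suppose that $\EE\cong F\udot\oplus(F\udot)^\vee[2]$ for a complex of bundles $F\udot=\{F^{-1}\to F^0\}$. Then
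\begin{align*}
\pm[M]^{\vir}&=\big[s\big((F\udot)^\vee\big)\cap c_F(M)\big]_{\rk F\udot}\,,\\
\pm\widehat\cO_M^{\vir}&=\left[\frac{\Lambda_M}{\Lambda\udot(F\udot)}\right]_{t=1}\cdot\sqrt{\det F\udot}.
\end{align*}
\end{cor}

\begin{proof}
Write $F_i=(F^{-i})^*$. By Lemma \ref{root} we may take $\theta$ to be the hyperbolic form, so that $T=F_0$ and $E=F_1\oplus F^{-1}$. Then $F^{-1}$ is a locally free summand of $\coker a$. By \eqref{cosec}, $|C|$ lies in the maximal isotropic subbundle $F_1$.

On classes supported there, the square root Gysin maps are $\pm0_{F_1}^!$ and $\pm\sqrt{\det F_1}\cdot0_{F_1}^*$ \cite[Sections 3 and 5]{OT}. With $\pi\colon C\to M$ the projection,
$$
0^!_{F_1}[C]=\big[c(F_1)\cap s(C)\big]_{\rk F\udot}\,,\qquad 0^*_{F_1}[\cO_C]=\big[\pi_*\cO_C\otimes\Lambda\udot F^{-1}\big]_{t=1}.
$$
Siebert's exact sequence of cones, applied to the perfect obstruction theory $\{E\to T^*\}$, gives $s(C)=s(F_0)\cap c_F(M)$ and $\pi_*\cO_C=\Lambda_M\otimes\Sym\udot F^0$; see \cite{Sie} and \cite[Section 4]{Th}. Substituting gives the result.
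\end{proof}

At an isolated point not even $\EE$ matters. Let $M$ be a fat point of embedding dimension $n\ge1$ which admits an Oh--Thomas theory of rank zero. Embed $M\subset\C^n$ and pick \emph{any} $2n$ local generators of its ideal. They turn $\PP(C_M\C^n)$ into a cycle $Z=\sum m_i[Z_i]$ in $\PP^{2n-1}$, of degree $d=\deg c_F(M)$. Up to projective transformations, $Z$ depends only on $M$. Let $H$ be the hyperplane class.

\begin{prop}\label{point}
For every Oh--Thomas theory of rank zero on $M$,
$$
(-1)^n\big(\deg[M]^{\vir}\big)^2=d^2-2\sum_{i,j}m_im_j\int\frac{(1+H)^{2n}}{1+2H}\cap s(Z_i\cap Z_j,Z_i\times Z_j).
$$
\end{prop}

\begin{proof}
Take \eqref{res} minimal, so $\rk T=n$ and $\rk E=2n$. As in \eqref{chart}, the cone $C\subset E$ comes from $2n$ generators of the ideal. So we may identify $[\PP(C)]$ with $Z$, which then lies in a smooth quadric $Q$.

Write $Z=d_+\ell_++d_-\ell_-$ in $A_{n-1}(Q)$, where $\ell_\pm$ are the classes of the two families of maximal linear subspaces. The map $\sqrt{0_E^!}$ takes the cones over them to $\pm1$. So $\deg[M]^{\vir}=d_+-d_-$, as in \cite{KORT}, while $d=d_++d_-$. The classes $\ell_++\ell_-$ and $\ell_+-\ell_-$ are orthogonal, with squares $2$ and $2(-1)^{n-1}$. Hence
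$$
2\,Z\cdot Z\ =\ d^2-(-1)^n(d_+-d_-)^2.
$$
Now compute $Z_i\cdot Z_j$ by \cite[Proposition 6.1]{Fu}, using $c(T_Q)=(1+H)^{2n}/(1+2H)$.
\end{proof}

\section{Points on spin fourfolds}\label{Spin}
To prove \eqref{mac} we must work in families. A \emph{family} will mean a smooth map $\cX\to B$ of smooth quasi-projective schemes, of relative dimension 4, with a line bundle $L$ and a square root $K^{1/2}$ of $K_{\cX/B}$. It need not be proper. Chow groups have rational coefficients from now on. Equivariant classes are defined by passing to finite dimensional approximations of the Borel construction, which are again families.

\subsection*{The virtual cycle}
Let $\cI$ be the universal ideal sheaf on $\pi\colon\cX\times_B\Hilb^n(\cX/B)\to\Hilb^n(\cX/B)$, and set
$$
\EE:=R\pi_*\big(R\mathcal Hom(\cI,\cI)_0\otimes K^{1/2}\big)[3].
$$
The trace-free complex $R\mathcal Hom(\cI,\cI)_0$ is supported on the universal subscheme, which is finite over the Hilbert scheme. So $\EE$ is perfect, and Serre duality gives it a form.

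Near a finite subscheme of a fibre we can trivialise $K^{1/2}$ and choose \'etale coordinates which separate its points. So locally $\Hilb^n(\cX/B)$ is $B\times\Hilb^n\C^4$, with $\EE$ pulled back from the second factor. The same applies to a sextic fourfold, where $\EE$ is the usual Oh--Thomas theory, of rank $2n$.

The proof of Proposition \ref{local} therefore applies. The smooth factor $B$ only adds a summand $\Omega_B$ to the local obstruction theories, and this does not alter their obstruction sheaves. We obtain a canonical cycle $\fc$ on $\fQ$, which is locally the product of $B$ with the cycle for $\C^4$.

We will need the matrix description of $\EE$ on $\Hilb^n\C^4$, as used in \cite{KR}. Write $T=\C^4$, let $V=\cO^{[n]}$ with its section $v=1$, and set $G^i=\Lambda^iT\otimes\End V$. Then, $GL(T)$-equivariantly, $R\pi_*R\mathcal Hom(\cI,\cI)_0$ is
\begin{equation}\label{quiver}
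G^0\longrightarrow G^1\oplus V\longrightarrow G^2\longrightarrow G^3\oplus(\Lambda^4T\otimes V^*)\longrightarrow G^4.
\end{equation}
Here $G\udot$ is the Koszul complex of commutators with the four coordinates. The other two maps are $g\mapsto gv$ and its transpose, up to sign.

To see this, extend $\cI=\{\cO\to V\}$ over the affine scheme of all commuting quadruples of matrices with a vector. Modulo multiples of the identity, $R\mathrm{Hom}(\cI,\cI)$ is filtered with pieces
\begin{gather*}
R\mathrm{Hom}(\cO,V)[-1]=V[-1],\qquad R\mathrm{Hom}(V,V)=G\udot,\\
R\mathrm{Hom}(V,\cO)[1]=\Lambda^4T\otimes V^*[-3].
\end{gather*}
The connecting maps are composition with $v$. There are no higher extensions, since the base is affine and $GL(V)\times GL(T)$ is reductive. This gives \eqref{quiver}.

Next we orient $\EE$. For $n=1$ its middle cohomology is the orthogonal bundle
$$
W:=\Lambda^2T_{\cX/B}\otimes K^{1/2}.
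$$
This is associated to a representation of the connected double cover of $GL_4$, so we can orient it once for all families. In terms of the Chern roots $s_i$ of $T_{\cX/B}$, we choose the orientation for which
\begin{align}\label{eW}
-\sqrt e(W)&=\tfrac18(s_1+s_2-s_3-s_4)(s_1-s_2+s_3-s_4)(s_1-s_2-s_3+s_4)\\
&=c_3-\tfrac12c_1c_2+\tfrac18c_1^3.\nonumber
\end{align}
Over the locus of $n$ distinct points, $\EE$ is locally an orthogonal sum of $n$ such complexes. They have even rank, so the product orientation does not depend on their order.

\begin{lem}\label{orient}
This orientation extends uniquely to $\Hilb^n(\cX/B)$.
\end{lem}

\begin{proof}
The Hilbert--Chow map to $\Sym^n(\cX/B)$ is proper with connected fibres \cite{Fo}, and distinct points are dense in $\Sym^n(\cX/B)$. So an extension is unique over any open subset of $\Sym^n(\cX/B)$. It is therefore enough to construct one over small analytic neighbourhoods in which the locus of distinct points is connected.

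Over such a neighbourhood, everything is identified with an open subset of $B\times\Hilb^n\C^4$. On $\Hilb^n\C^4$ the line bundle $\det\EE$ is trivial by \eqref{quiver}, and units are constant modulo nilpotents. So $\EE$ is orientable there, and one of its two orientations gives the extension.
\end{proof}

We can now define
$$
[\Hilb^n(\cX/B)]^{\vir}:=\sqrt{0^!}\,[\fc]\ \in\ A_{\dim B+n}\big(\Hilb^n(\cX/B)\big).
$$
For $n=1$ this is $\sqrt e(W)\cap[\cX]$. For a Calabi--Yau fourfold with $K^{1/2}=\cO$ it is the Oh--Thomas cycle, by Proposition \ref{local}.

\subsection*{Connected classes}
The plan is to localise the logarithm of \eqref{mac} to the small diagonal of $X^n$, and to compute it there by divisibility. For threefolds these ideas are due to Li \cite{Li} and to \cite{MNOP}. We localise by a variant of Nesterov's wall crossing to the Fulton--MacPherson space \cite{Ne}, carried out on smooth varieties.

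By \cite[Example 1.7.6]{Fu} there is a unique $S_n$-invariant class $\xi_n\in A^{4n}(\cX^n_B)$ with the same pushforward to $\Sym^n(\cX/B)$ as
$$
n!\,e\big(L^{[n]}\big)\cap[\Hilb^n(\cX/B)]^{\vir}.
$$
A \emph{marked family} is a family with sections $x_i$ indexed by a set $S$ of size $n$. Pulling back $\xi_n$ by the sections gives $\xi_S\in A^{4n}(B)$. These classes have three properties.
\begin{enumerate}
\item[(a)] They commute with base change.
\item[(b)] They depend only on a Zariski neighbourhood of the sections.
\item[(c)] If $S=S'\sqcup S''$, and the sections in $S'$ never meet those in $S''$, then $\xi_S=\xi_{S'}\xi_{S''}$.
\end{enumerate}
Property (a) holds because $\fc$ is locally constant over $B$ and $\sqrt{0^!}$ is bivariant. Property (b) is restriction to an open subset of $\Sym^n(\cX/B)$. For (c), pull back to the space of pairs of disjoint 0-cycles, which is \'etale over $\Sym^n(\cX/B)$. There the Hilbert scheme is a fibre product, and $\EE$ and $L^{[n]}$ are direct sums. The cycle $\fc$ is the product cycle by Proposition \ref{local}, and the orientation is the product orientation by the uniqueness argument in Lemma \ref{orient}. So (c) follows from the multiplicativity of $\sqrt{0^!}$.

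Define connected classes $\eta_S$ recursively by
$$
\xi_S=\sum_{S=J_1\sqcup\dots\sqcup J_k}\eta_{J_1}\cdots\eta_{J_k},
$$
summing over unordered partitions of $S$. They satisfy (a) and (b). By induction on $n$,
\begin{equation}\label{van}
\eta_S=0\text{ in the situation of (c), if $S'$ and $S''$ are nonempty.}
\end{equation}
Let $\eta_n\in A_0(X^n)$ be the connected class of the tautological marked family $X\times X^n\to X^n$. By the exponential formula, the left hand side of \eqref{mac} is
\begin{equation}\label{exp}
\exp\sum_{n\ge1}\frac{q^n}{n!}\deg\eta_n.
\end{equation}

\subsection*{Wall crossing}
Fix a marked family with $n\ge2$, and write $\eta(B)$ for its class $\eta_S$. Let $J\subset S$ have at least two elements, and pick $j\in J$. Let $\iota\colon Z\hookrightarrow B$ be a smooth closed subscheme of positive codimension, with normal bundle $N$. Assume that over $Z$ the sections in $J$ coincide and miss all the other sections.

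Let $\C^*$ act on $\PP^1$ with tangent weight $-1$ at $0$. We write $\mathfrak t$ for the weight one character and $t=c_1(\mathfrak t)$. Set
$$
\cB:=\Bl_{Z\times0}(B\times\PP^1),
$$
with exceptional divisor $D$. Blow up $\cX\times_B\cB$ along $x_j(D)$, and let $\widetilde\cX$ be the open subset on which the result is smooth over $\cB$. Over a point of $D$, its fibre is the disjoint union of the old fibre minus $x_j$ and a new copy of $\C^4$.

The centre $x_j(D)$ has codimension 5, so the relative canonical bundle changes by four times the exceptional divisor. Twisting $K^{1/2}$ by twice this divisor, and pulling back $L$, makes $\widetilde\cX\to\cB$ a $\C^*$-equivariant family. The sections all lift. If $\delta$ is a local equation for $D$, then for $i\in J$ the lift of $x_i$ has coordinates
\begin{equation}\label{bubble}
(x_i-x_j)/\delta.
\end{equation}
Restricting to the proper transform of $B\times0$ gives a marked family over $p\colon B'=\Bl_ZB\to B$.

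\begin{lem}\label{wall}
We have
$$
\eta(B)\ =\ p_*\eta(B')+\iota_*\left[\frac{\widetilde\eta}{e(N\otimes\mathfrak t)}\right]_{t^0}.
$$
Here $\widetilde\eta=0$ if $J\ne S$. If $J=S$ then $\widetilde\eta$ is the equivariant connected class of the vector bundle $x_j^*T_{\cX/B}|_Z\otimes\mathfrak t$, marked by $n$ copies of the zero section.
\end{lem}

\begin{proof}
The fixed locus of $\cB$ consists of $B\times\infty$, of $B'$, and of the copy of $Z$ in which $D$ meets the proper transform of $Z\times\PP^1$. Over the first two, $\C^*$ acts trivially on the family. Let $\widetilde\eta$ be the restriction of the equivariant class $\eta(\cB)$ to the third. By localisation \cite{EG}, the pushforward of $\eta(\cB)$ to $B$ is
$$
\frac{\eta(B)}t\ +\ p_*\frac{\eta(B')}{-t-[p^{-1}Z]}\ +\ \iota_*\frac{\widetilde\eta}{-t\,e(N\otimes\mathfrak t)}\,.
$$
This is polynomial in $t$. The vanishing of its $t^{-1}$ coefficient is the stated formula.

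Over the third fixed locus, the new components of the fibres form the bundle $x_j^*T_{\cX/B}|_Z\otimes\mathfrak t$. By \eqref{bubble} the sections in $J$ are its zero section, while the other sections lie in the old components. So $\widetilde\eta$ is as described, by \eqref{van} and (b).
\end{proof}

\begin{lem}\label{zero}
If there is no point of $B$ over which all $n$ sections coincide, then $\eta(B)=0$.
\end{lem}

\begin{proof}
We use induction on the number of subsets $J\subset S$, with $|J|\ge2$, whose sections coincide somewhere. If there are none we apply \eqref{van}. Otherwise choose a maximal such $J$, and let $I_J\subset\cO_B$ be the ideal of its coincidence locus. Then $J\ne S$, and over this locus the sections in $J$ miss the others. On any component of $B$ where $I_J=0$ we are done by \eqref{van}.

On the other components, blowing up a smooth $Z\subset V(I_J)$ gives $\eta(B)=p_*\eta(B')$ by Lemma \ref{wall}. It creates no new coincidences, and by \eqref{bubble} it divides $I_J$ once by the ideal of the exceptional divisor. Hironaka's order reduction for the marked ideal $(I_J,1)$ \cite[Theorem 3.69]{Ko} says that some finite sequence of such steps makes $I_J$ the unit ideal. This completes the induction.
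\end{proof}

\subsection*{Proof of (\ref{mac})}
First take $\cX=\C^4$, with all sections at the origin. We work equivariantly for the torus with weights $s_1,\dots,s_4$ on $\C^4$, weight $-\frac12\sum s_i$ on $K^{1/2}$, and weight $m$ on $L$. Then $\xi_S$ and $\eta_S$ are homogeneous polynomials of degree $4n$ in $s_1,\dots,s_4,m$. We find three factors of $\eta_S$.

The section $1$ of $\cO^{[n]}$ vanishes nowhere. So $m$ divides $e(L^{[n]})$, and hence every $\xi_J$ and $\eta_S$.

The twist of \eqref{quiver} by $K^{1/2}$ has a form, given by wedge product and trace. For this form $W\otimes\mathrm{id}_V$ is an orthogonal direct summand, since the identity is central and commutators are trace-free. Now $\End(\EE)$ is a finite graded module over the functions on $\Sym^n\C^4$, so its invariant part is finite dimensional. By Lemma \ref{root}, our form is therefore isometric to the Serre duality form. By \eqref{cosec} the cycle $\fc$ lies in the orthogonal complement of $W$, so $\sqrt e(W)$ divides the virtual cycle. Hence it divides every $\xi_J$ and $\eta_S$.

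Finally, let $n-1$ of the sections move, so that the base is $(\C^4)^{n-1}$. This does not change the equivariant Chow ring. By Lemma \ref{zero} the connected class vanishes away from the origin, so it is pushed forward from the origin. Thus $(s_1s_2s_3s_4)^{n-1}$ divides $\eta_S$.

By \eqref{eW} these three factors are pairwise coprime. Their degrees add up to $4n$, so
\begin{equation}\label{an}
\eta_S\ =\ a_n\,c_1(L)\,\sqrt e(W)\,e(T)^{n-1}
\end{equation}
for some $a_n\in\Q$, with $a_1=1$. By (a) and the splitting principle, \eqref{an} holds for any family which is a rank 4 vector bundle $T$ marked by its zero section.

Now apply Lemma \ref{wall} to $B=X^n$, with $J=S$ and $Z$ the small diagonal, so that $N=T_X^{\oplus(n-1)}$. By \eqref{bubble} the sections never all coincide over $B'$, so $\eta(B')=0$ by Lemma \ref{zero}. Replacing $T_X$ by $T_X\otimes\mathfrak t$ does not change $W$, so \eqref{an} gives
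$$
\deg\eta_n=-a_ny,\qquad\text{where }\ y:=\int_Xc_1(L)\big(c_3-\tfrac12c_1c_2+\tfrac18c_1^3\big).
$$
By \eqref{exp}, the coefficient of $q^n$ on the left of \eqref{mac} is therefore a universal polynomial in $y$, with leading term $(-y)^n/n!$. The same is true on the right.

Park \cite{Pa} proves \eqref{mac}, for some choice of orientations, when $X$ is Calabi--Yau and $L$ has a smooth connected divisor. Since $\Hilb^nX$ is connected, his virtual cycle is ours up to sign. Take $X$ to be a sextic and $L=\cO(k)$ with $k\ge1$, so that $y=-420k$. Then our two polynomials agree up to sign at infinitely many values of $y$. Their leading terms are equal, so they coincide. \qed

\section{The Behrend function}\label{Beh}
Let the components of $\fC_M$ have multiplicities $m_i$ and supports $S_i\subset M$. The Behrend function is $\nu_M=\sum(-1)^{\dim S_i}m_i\Eu_{S_i}$, where $\Eu$ is the local Euler obstruction. Behrend \cite{Be} shows that it computes the virtual count when the obstruction theory has a \emph{symmetric} self-duality. He uses the symmetry to prove that the cone is Lagrangian. The jets of Section \ref{Rig} show this without it.

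\begin{thm}
Let $M$ be projective, with a perfect obstruction theory whose obstruction sheaf is isomorphic to $\Omega_M$. Then $\deg[M]^{\vir}=\chi(M,\nu_M)$.
\end{thm}

\begin{proof}
Embed $M$ in a smooth projective variety $P$. The surjection $\Omega_P|_M\to\Omega_M\cong\Ob$ turns $\fc$ into a cycle $\sum m_i[Z_i]$ in $\Omega_P$, with $Z_i$ lying over $S_i$. The virtual dimension is $\dim\Omega_M|_x-\dim\Ob|_x=0$, so $\dim Z_i=\dim P$. We claim that $Z_i$ is the conormal variety of $S_i$. By dimension, it is enough to show that a general point of $Z_i$ annihilates the tangent space of $S_i$.

Work in a chart \eqref{chart}, where $\Omega_M=\coker(ds^*)$. The isomorphism $\Ob\to\Omega_M$ lifts to maps $\alpha\colon\cO_A^r\to\Omega_A$ and $\beta\colon T_A\to(\cO_A^r)^*$ with
\begin{equation}\label{ab}
\alpha\circ ds\ \equiv\ ds^*\circ\beta\pmod I.
\end{equation}
Let $C_i\subset|C|$ be the component corresponding to $Z_i$. By \eqref{arcs} and the uncountability of $\C$, it is dominated by a reduced irreducible component $Y$ of some $Y_m$. Let $\gamma\in Y$ be general, with $\ob_m(\gamma)=(x,v)$.

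By generic smoothness, any vector in $T_xS_i$ is $w(0)$ for some $w\in T_\gamma Y\subset\gamma^*T_A$. As $w$ is tangent to $Y_m$, we have $ds(w)\equiv0$ modulo $t^m$. We also have $s(\gamma)\equiv0$ and $ds(\dot\gamma)\equiv mt^{m-1}v$ modulo $t^m$. So \eqref{ab} gives
$$
mt^{m-1}\big\langle\alpha(v),w(0)\big\rangle\ \equiv\ \big\langle\alpha\,ds(\dot\gamma),w\big\rangle\ \equiv\ \big\langle\beta(\dot\gamma),ds(w)\big\rangle\ \equiv\ 0\pmod{t^m}.
$$
Thus $\alpha(v)$ annihilates $T_xS_i$, proving the claim.

By the microlocal index theorem \cite[Section 4]{Be}, the conormal variety of $S_i$ meets the zero section of $\Omega_P$ with intersection number $(-1)^{\dim S_i}\chi(S_i,\Eu_{S_i})$. Multiplying by $m_i$ and summing over $i$ gives $\chi(M,\nu_M)$.
\end{proof}

\end{document}
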